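\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[a4paper,textwidth=15cm,textheight=24cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\m}{^{-1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\rk}{\mathop{\mathrm{rk}}}
\newcommand{\gp}[1]{\langle #1\rangle}

\begin{document}

\title{Graphs of free groups with cyclic edge groups:\\ the rank problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no algorithm computes the rank (the least number of generators) of the fundamental group of a finite graph of free groups with cyclic edge groups. This holds even if one vertex group is free of rank 2 and all the others are cyclic, whereas Levitt gave a formula for the rank when all vertex groups are cyclic. In the other direction, we give an algorithm computing the rank of every balanced (equivalently, subgroup separable) group in this class.
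\end{abstract}

\section{Introduction and statement of results}

We consider fundamental groups $G$ of finite graphs of groups with finitely generated free vertex groups and infinite cyclic edge groups. Examples are hyperbolic surface groups, doubles of free groups along a word, and the generalized Baumslag--Solitar (GBS) groups, for which all vertex groups are $\Z$.

These groups have served as a test case for subgroup separability \cite{Wi}, cubulation \cite{HW}, the existence of one-ended subgroups \cite{Wil}, and quasi-isometric rigidity \cite{SW}. Their subgroup membership problem is solvable \cite{KWM}, so one can decide whether a given finite set generates $G$.

The rank $\rk(G)$, the least cardinality of a generating set, is known to be computable in two opposite situations. If $G$ is a GBS group, Levitt \cite{Le} reads it off the graph of groups by an explicit formula. If $G$ is hyperbolic, it is locally quasiconvex \cite{BW}, and an algorithm of Kapovich and Weidmann applies \cite{KW1,KW2}. It is natural to expect a common generalization, which would be an effective form of Grushko's theorem for cyclic splittings. We show that there is none.

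Here is a small example of what can happen. Let
\[
G_q=\gp{a,b,s,t,u\mid s^2=a^4,\ t\m a^3t=a^6,\ u\m bu=a^4ba^qb\m}.
\]
Since $a\in\gp{a^4,t}$, this group is generated by $s,t,u,b$. If $6$ divides $q$, the single element $bt$ can replace both $b$ and $t$. Indeed, it conjugates $a^{2q}\in\gp s$ to $ba^qb\m$, so $\gp{s,u,bt}$ contains the right-hand side of the last relation, then $b$, then $t$. It follows from Proposition \ref{red} that $G_q$ has rank 3 if $6$ divides $q$, and rank 4 for all other $q\ge1$.

With several stable letters $t_i$ in place of $t$, saving a generator requires a basis of the free group $\gp{t_1,\dots,t_n}$ whose elements conjugate prescribed powers of $a$ into $\gp s$. The existence of such a basis turns out to be undecidable.

\begin{thm}[Theorem \ref{undec}]\label{main1}
There is no algorithm computing the rank of the fundamental group of a finite graph of free groups with cyclic edge groups.

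More precisely, there is an integer $r$ such that it is undecidable whether $\rk(G)=r$ or $\rk(G)=r+1$, for $G$ in a computable sequence of such groups in which one vertex group is $F_2$ and the others are $\Z$.
\end{thm}

The Euler characteristic of $G$ is the sum of the numbers $1-\rk(G_v)$ over the vertex groups. It vanishes exactly in Levitt's case, and it equals $-1$ in Theorem \ref{main1}. So computability is lost at the first step beyond GBS groups.

The rank problem was shown to be unsolvable for hyperbolic groups by Baumslag, Miller and Short \cite{BMS}, using the Rips construction. In their examples one cannot even decide whether two given elements generate. In ours every candidate generating set can be tested, and the difficulty is that the smallest generating sets consist of words whose length has no computable bound.

The proof relies on relations $t\m a^\lambda t=a^\mu$ with $\lambda\ne\mu$. Our second result says that such relations are the only obstruction. Following Wise, $G$ is \emph{balanced} if $g\m x^pg=x^q$ with $x\ne1$ implies $|p|=|q|$. In our class this is equivalent to subgroup separability \cite{Wi}, and it implies that $G$ is virtually special \cite{HW,SW}.

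\begin{thm}[Theorem \ref{dec}]\label{main2}
There is an algorithm which, given a finite graph of free groups with cyclic edge groups whose fundamental group $G$ is balanced, computes $\rk(G)$ and a generating set of that cardinality.
\end{thm}

Balanced groups may contain $F_2\times\Z$, so Theorem \ref{main2} goes well beyond the hyperbolic case. The closest earlier work is that of Weidmann and Weller \cite{WW}, who prove finiteness results for subgroups of bounded rank in relatively hyperbolic groups. As they explain, twisting along edge groups produces infinitely many conjugacy classes of isomorphic subgroups. We deal with this by forgetting how the groups in a folding sequence map to $G$. What remains is a path in a finite set of presentations, and such a path can be shortened. We do not know whether Theorem \ref{main2} extends to all residually finite groups in the class.

Both proofs use foldings in the sense of Stallings \cite{St} and Dunwoody \cite{Du}, in the combinatorial form given in \cite{KWM}. Levitt's plateaux \cite{Le} are used to locate a generator in Section \ref{sundec} and to bound the size of graphs in Section \ref{sdec}. Viewing the prime valuations of an exponent as counters goes back to Anshel \cite{An} (see also \cite{ACK,Be}). Encoding multiplication by exponent sums in powers of a word goes back to B\"uchi and Senger \cite{BS} (see also \cite{CG}).

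\section{Preliminaries}\label{prel}

Throughout, $\Gamma$ is a finite connected graph of groups with at least one edge. Each vertex group $G_v$ is free with a given finite basis, each edge group is $\Z$, and $G$ is the fundamental group. An oriented edge $\varepsilon$ has origin $o(\varepsilon)$ and opposite $\bar\varepsilon$. The first Betti number of a graph is denoted by $\beta$.

Choosing a maximal subtree, we view the $G_v$ as subgroups of $G$. We have generators $c_\varepsilon\in G_{o(\varepsilon)}$ of the edge groups, and elements $t_\varepsilon=t_{\bar\varepsilon}\m$, trivial on the subtree, with $t_\varepsilon\m c_\varepsilon t_\varepsilon=c_{\bar\varepsilon}$. We use Britton's lemma in the following form. Let $g_0t_{\varepsilon_1}g_1\cdots t_{\varepsilon_k}g_k$ be a product along a closed path at $v$, with $k\ge1$ and each $g_i$ in the relevant vertex group. If it belongs to $G_v$, then $\varepsilon_{i+1}=\bar\varepsilon_i$ and $g_i\in\gp{c_{\varepsilon_{i+1}}}$ for some $i$.

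The \emph{Schreier graph} of a subgroup $H$ of a free group is the associated covering of the rose; its vertices are the cosets $Hg$. A \emph{Stallings graph} of $H$ is a finite connected subgraph containing the core.

The following objects are the $\mathbb A$-graphs of \cite{KWM}.

\begin{dfn}[carrier]
A \emph{carrier} is a finite connected graph $\Lambda$ with a graph morphism $\pi:\Lambda\to\Gamma$, a subgroup $H_x\subset G_{\pi(x)}$ for each vertex $x$, and an element $\gamma_e\in G_{\pi(o(e))}$ for each oriented edge $e$.
\end{dfn}

We write $G_x,c_e,t_e$ for $G_{\pi(x)},c_{\pi(e)},t_{\pi(e)}$, and we set
\[
\ell_e=\gamma_et_e\gamma_{\bar e}\m,\qquad \hat c_e=\gamma_ec_e\gamma_e\m,
\]
so that $\ell_e\m\hat c_e\ell_e=\hat c_{\bar e}$. We define $\kappa_e\ge0$ by $H_{o(e)}\cap\gp{\hat c_e}=\gp{\hat c_e^{\,\kappa_e}}$.

An element is \emph{read from $x$ to $x'$} if it equals $h_0\ell_{e_1}h_1\cdots\ell_{e_k}h_k$, where $e_1,\dots,e_k$ is a path from $x$ to $x'$ and each $h_i$ lies in the group $H_y$ of the vertex $y$ reached after $i$ steps. The carrier is \emph{full} if every element of $G$ is read from $x$ to $x'$. This does not depend on $x$ and $x'$.

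If $G$ is generated by $r$ elements, writing them as products along closed paths yields a full carrier which is a subdivided rose with $r$ petals, with all $H_x$ trivial.

Two distinct edges $e,e'$ with the same origin $x$ and the same image in $\Gamma$ are \emph{foldable} if $H_x\gamma_e\gp{c_e}=H_x\gamma_{e'}\gp{c_e}$. In this case write $\gamma_{e'}=h\gamma_ec_e^k$ with $h\in H_x$, and let $g=\gamma_{\bar e}c_{\bar e}^k\gamma_{\bar e'}\m$. Then
\begin{equation}\label{fold}
\ell_{e'}=h\ell_eg,\qquad \hat c_{e'}=h\hat c_eh\m,\qquad \hat c_{\bar e}=g\hat c_{\bar e'}g\m.
\end{equation}
Let $y,y'$ be the terminal vertices of $e,e'$. We \emph{fold} the pair as follows. If $y=y'$, we delete $e'$ and replace $H_y$ by $\gp{H_y,g}$. If $y\ne y'$, we may assume $y'\ne x$. We then replace $\gamma_f$ by $g\gamma_f$ for all edges $f$ with origin $y'$, delete $e'$, and merge $y,y'$ into one vertex with group $\gp{H_y,gH_{y'}g\m}$. By (\ref{fold}), folding a full carrier gives a full carrier with one edge fewer.

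\begin{lem}\label{folded}
Suppose that a full carrier has no foldable pair, and that $\kappa_e=\kappa_{\bar e}$ for all $e$. Then $H_x=G_x$ for all $x$, and $\pi$ is injective.
\end{lem}

\begin{proof}
Let $\pi(x)=\pi(x')$ and $g\in G_x$. Read $g$ from $x$ to $x'$ along a path $e_1,\dots,e_k$ with $k$ minimal. If $k\ge1$, Britton's lemma gives $i$ such that $\bar e_i$ and $e_{i+1}$ have the same image and $\gamma_{\bar e_i}\m h_i\gamma_{e_{i+1}}\in\gp{c_{e_{i+1}}}$. As there is no foldable pair, $e_{i+1}=\bar e_i$, and $h_i$ is a power of $\hat c_{\bar e_i}$. Then $\ell_{e_i}h_i\ell_{e_i}\m\in H_{o(e_i)}$, and the path can be shortened. So $k=0$, that is, $x=x'$ and $g\in H_x$. It follows that two distinct edges with the same image would be foldable.
\end{proof}

\section{Groups whose rank is not computable}\label{sundec}

Given $n\ge1$ and positive integers $m$, $\lambda_i,\mu_i$ ($1\le i\le n$) and $q_j$ ($0\le j\le n$), we define
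\begin{equation}\label{pres}
G=\gp{a,b,s,u,t_1,\dots,t_n\mid s^2=a^m,\ \ t_i\m a^{\lambda_i}t_i=a^{\mu_i},\ \ u\m bu=w},
\end{equation}
where
\[
w=\prod_{j=0}^nb^ja^{q_j}b^{-j}=a^{q_0}ba^{q_1}b\cdots ba^{q_n}b^{-n}.
\]
The graph $\Gamma$ has three vertices $v_s,v_a,v_b$, with groups $\gp s$, $\gp a$ and $F(a,b)$. One edge joins $v_a$ to $v_s$ and carries $\gp{a^m}=\gp{s^2}$. One edge joins $v_a$ to $v_b$ and carries $\gp a$. There are $n$ loops $t_i$ at $v_a$ and one loop $u$ at $v_b$.

Theorem \ref{main1} follows from the next statement, applied to a set $\calk$ which is not recursive.

\begin{thm}\label{undec}
Let $\calk\subset\N$ be recursively enumerable. There exist an integer $n$ and an algorithm which, given $k\in\N$, produces a presentation (\ref{pres}) such that $\rk(G)=n+2$ if $k\in\calk$, and $\rk(G)=n+3$ otherwise.
\end{thm}

\subsection{A reduction to bases of a free group}

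Let $F\subset G$ be the free group with basis $t_1,\dots,t_n$. We will always assume:
\begin{itemize}
\item[$(*)$] for every prime $p$ dividing $m$, there is $i$ such that $p$ divides exactly one of $\lambda_i,\mu_i$.
\end{itemize}

\begin{dfn}[compatible]
A tuple $(g_0,\dots,g_n)$ of elements of $F$ is \emph{compatible} if $g_j\m a^{q_j}g_j\in\gp{a^m}$ for every $j$.
\end{dfn}

\begin{prop}\label{red}
If there is a compatible tuple such that $g_0\m g_1,\dots,g_0\m g_n$ is a basis of $F$, then $\rk(G)=n+2$. Otherwise $\rk(G)=n+3$.
\end{prop}

The idea is that a generating set of cardinality $n+2$ has to produce $w$ before it produces $b$. By the next lemma, this takes $n+1$ different conjugates of powers of $a$, and that uses up all available generators.

\begin{lem}\label{cactus}
Let $K\subset F(a,b)$ be a subgroup generated by the $K$-conjugates of $\nu$ elements $\gamma_ia^{k_i}\gamma_i\m$, with $k_i\ge1$ and with pairwise distinct double cosets $K\gamma_i\gp a$.
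\begin{enumerate}
\item If $\gamma a^k\gamma\m\in K$ with $k\ne0$, then there is $i$ such that $\gamma\in K\gamma_i\gp a$ and $k_i$ divides $k$.
\item $K$ contains no conjugate of a non-trivial power of $b$.
\item If $K$ contains a conjugate of a non-trivial power of $w$, then $\nu\ge n+1$. If moreover $\nu=n+1$, the elements may be numbered from $0$ to $n$ so that $k_j$ divides $q_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ be the Schreier graph of $K$. The closed path labelled $a^{k_i}$ at $K\gamma_i$ winds around an embedded circle $O_i$ made of $a$-edges. These circles are disjoint because the double cosets are distinct. The $\nu$ closed paths generate $H_1(\Sigma;\Z)$. So $O_i$ has length exactly $k_i$, and every edge outside the circles separates $\Sigma$. A closed path labelled by a non-trivial power of a letter winds around an embedded circle, which must then be some $O_i$. This proves 1 and 2.

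Consider a closed path labelled $w^k$, with $k\ge1$. It crosses a separating edge equally often in both directions, and it crosses $a$-edges only positively. So each syllable $a^{q_j}$ is read on one of the circles. The exponent sum of $b$ vanishes on $K$ and defines a height on the vertices of $\Sigma$. The syllables $a^{q_0},\dots,a^{q_n}$ are read at $n+1$ different heights, the same for each copy of $w$. Hence $\nu\ge n+1$.

If $\nu=n+1$, number the circles so that $a^{q_j}$ is always read on $O_j$. For $0\le j<n$ there is exactly one edge $f_j$ from $O_j$ to $O_{j+1}$, and it separates $O_0$ from $O_n$. The subword $b^{-n}$ labels a path of length $n$ from $O_n$ to $O_0$, which is therefore $\bar f_{n-1}\cdots\bar f_0$. It follows that our closed path leaves each $O_j$ at the vertex where it entered. So $k_j$ divides $q_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{red}]
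Killing $a$ and $b$ maps $G$ onto $\Z/2\Z*F_{n+1}$, so $\rk(G)\ge n+2$.

We claim that $a\in\gp{a^m,F}$. This group meets $\gp a$ in some $\gp{a^k}$ with $k$ dividing $m$. Suppose that a prime $p$ divides $k$. By $(*)$ and symmetry, we may assume that $p$ divides $\lambda_i$ but not $\mu_i$. Conjugating $a^{\mathrm{lcm}(k,\lambda_i)}$ by $t_i$ gives a power of $a$ whose exponent has smaller $p$-adic valuation than $k$, a contradiction. By the claim, $G=\gp{s,b,u,F}$ has rank at most $n+3$.

Given a tuple as in the statement, consider the subgroup generated by the $n+2$ elements
\[
g_0sg_0\m,\qquad u,\qquad b^jg_jg_0\m\quad(1\le j\le n).
\]
For $0\le j\le n$ it contains $b^jg_j\gp{a^m}g_j\m b^{-j}$, hence $b^ja^{q_j}b^{-j}$. It therefore contains $w$, then $b$, then all $g_jg_0\m$. These generate $F$, so the subgroup also contains $s$ and equals $G$.

We now suppose that $\rk(G)=n+2$, and we construct a tuple.

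$\bullet$ We first locate a generator. Start with a full carrier with trivial groups and $\beta=n+2$. By Lemma \ref{folded} we can keep folding as long as all groups are trivial. We thus reach a full carrier $\Lambda$ with $\beta(\Lambda)\le n+1$, in which one group $H_{x_0}$ is infinite cyclic and all others are trivial. Then $G$ is generated by $\beta(\Lambda)$ elements and a conjugate of $H_{x_0}$. The quotient $\Z/2\Z*F_{n+1}$ shows that $\beta(\Lambda)=n+1$ and that $x_0$ lies over $v_s$.

Since $\Lambda$ is full, $\pi$ induces a surjection $\pi_*$ between the topological fundamental groups of $\Lambda$ and $\Gamma$. Both are free of rank $n+1$, so $\pi_*$ is an isomorphism.

$\bullet$ Given any carrier with a base vertex $x_0$ over $v_s$, consider the subgraph spanned by the vertices over $v_s$ and $v_a$, and let $C$ be its component containing $x_0$. An \emph{input} at a vertex $x$ over $v_b$ is an edge from $x$ to $C$. Say that the carrier is \emph{tame} if:
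\begin{enumerate}[(i)]
\item $\pi_*$ is an isomorphism;
\item $(H_x)_{x\in C}$ is the smallest family of subgroups such that $H_{x_0}=\gp s$ and $\kappa_e=\kappa_{\bar e}$ for all edges of $C$; all other vertices over $v_s$ or $v_a$ carry the trivial group;
\item for $x$ over $v_b$, the group $H_x$ is generated by the $H_x$-conjugates of the elements $\hat c_e^{\,\kappa_{\bar e}}$, where $e$ ranges over the inputs at $x$.
\end{enumerate}
The smallest family in (ii) exists because the conditions pass to intersections. Its groups are non-trivial because $C$ is connected. It does not depend on the $\gamma_e$, because $\gp s$ and $\gp a$ are abelian.

The carrier found above becomes tame if we enlarge its groups. So we may choose a full tame carrier $\Lambda$ with as few edges as possible.

We claim that it has no foldable pair. Otherwise we fold. By (i) the two edges have distinct terminal vertices, so (i) is preserved. The old subgraph $C$ maps into the new one. The smallest family on the new subgraph, pulled back to the old one, satisfies the conditions of (ii), so it contains the old family. We may thus restore (ii) by enlarging groups. We then add the new elements $\hat c_e^{\,\kappa_{\bar e}}$ to the groups over $v_b$. By (\ref{fold}), the element associated to an old input, even a deleted one, has become an $H_x$-conjugate of a power of the element associated to a new input. So (iii) holds, and we have contradicted minimality.

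$\bullet$ Lemma \ref{cactus} now applies to $H_x$ for every $x$ over $v_b$. In particular $H_x\ne G_x$, so by Lemma \ref{folded} there is an edge with $\kappa_e\ne\kappa_{\bar e}$. By (ii) and the first assertion of Lemma \ref{cactus}, it lies over the loop $u$. Orient it so that $\kappa_e\ne0$, and let $x$ be its origin. By the second assertion, $H_x$ contains a conjugate of a non-trivial power of $w$. So the number $\nu$ of inputs at $x$ is at least $n+1$.

Let $\Lambda_0$ be the union of $C$ and these inputs. Then
\[
n\le\beta(C)+\nu-1=\beta(\Lambda_0)\le\beta(\Lambda)=n+1.
\]
Suppose that $\beta(\Lambda_0)=n+1$. Then $\Lambda$ is obtained from $\Lambda_0$ by attaching trees, each at a single vertex, and $e$ is the first edge of such a tree. No vertex beyond $e$ belongs to $C$ or is adjacent to $C$, so these vertices carry trivial groups. Deleting them gives a smaller full tame carrier, a contradiction. Hence $C$ is a tree and $\nu=n+1$.

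By Lemma \ref{cactus}, the inputs at $x$ may be numbered so that the $j$-th one ends at a vertex $y_j\in C$ with $a^{q_j}\in H_{y_j}$. Let $g_j\in F$ be the product of the elements $t_f$ along the segment of $C$ from $y_j$ to $x_0$. As $C$ is a tree, the family in (ii) is obtained by propagating outwards from $x_0$: if $f$ is an edge of $C$ pointing towards $x_0$, then $H_{o(f)}=\gp{c_f^{\kappa_{\bar f}}}$, so $t_f\m H_{o(f)}t_f\subset H_{o(\bar f)}\cap\gp{c_{\bar f}}$. The last edge of the segment lies over the edge joining $v_a$ to $v_s$. Thus $g_j\m H_{y_j}g_j\subset\gp{a^m}$, and the tuple is compatible.

Finally, the image of $\pi_1(\Lambda_0,x_0)$ under $\pi_*$ is generated by the elements $g_0\m g_j$. By (i) it is a free factor of rank $n$ of $F*\gp u$. Being contained in $F$, it equals $F$.
\end{proof}

\subsection{Counters}

We now show that compatibility can express linear inequalities on exponent sums. Elements of $F$ are viewed as reduced words.

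\begin{dfn}[constraint]
Let $j$ be an index, $\delta:F\to\Z$ a homomorphism, and $\theta$ an integer. A \emph{constraint} on $(g_0,\dots,g_n)$ is a condition of one of two types:
\begin{enumerate}[(I)]
\item $\delta(g_j)\ge\theta$, where $\delta\ne0$;
\item $\delta\ge\theta$ \emph{at the letters of $Y$} in $g_j$, where $Y\subset\{t_1,\dots,t_n\}$. This means that $\delta(h)\ge\theta$ for every prefix $h$ of $g_j$ ending just before or just after an occurrence of a letter of $Y^{\pm1}$.
\end{enumerate}
\end{dfn}

For instance, type II with $\delta=0$ and $\theta=1$ forbids the letters of $Y$ in $g_j$.

\begin{lem}\label{count}
Consider finitely many constraints, and an integer $M\ge1$ bounding all the numbers $|\theta|$. One can compute integers $m,\lambda_i,\mu_i,q_j$ satisfying $(*)$ such that:
\begin{enumerate}
\item every compatible tuple satisfies the constraints;
\item a tuple satisfying the constraints is compatible, provided that $\delta(h)\ge-M$ for every $\delta$ appearing in a constraint and every prefix $h$ of every $g_j$.
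\end{enumerate}
\end{lem}

\begin{proof}
Assign a different prime $p$ to each constraint. No other primes will occur, so it suffices to define the valuations $v_p$. Let the constraint concern $g_j$, with data $\delta,\theta$. Set $\eta_i=2M$ if it has type II and $t_i\in Y$, and $\eta_i=0$ otherwise. Define
\[
v_p(\lambda_i)=\eta_i+\max(-\delta(t_i),0),\qquad v_p(\mu_i)=\eta_i+\max(\delta(t_i),0),
\]
\[
v_p(q_j)=2M-\theta,\qquad v_p(q_l)=3M\quad(l\ne j).
\]
Let $v_p(m)$ be $2M$ for type I and $0$ for type II. Condition $(*)$ holds since $\delta\ne0$ in type I.

By Britton's lemma, $g\m a^qg$ belongs to $\gp a$ if and only if we stay in $\gp a$ when conjugating by the letters of $g$ one after the other. After a prefix $h$, the exponent has $p$-adic valuation $v_p(q)+\delta(h)$. A letter $t_i^{\pm1}$ can be applied if and only if, for every $p$, this quantity is at least $\eta_i$ both before and after the letter. The final element lies in $\gp{a^m}$ if and only if $v_p(q)+\delta(g)\ge v_p(m)$ for every $p$.

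For $g=g_j$ and $q=q_j$, the inequality $v_p(q)+\delta(h)\ge2M$ says that $\delta(h)\ge\theta$. This proves 1. Under the hypothesis of 2, the quantity $v_p(q)+\delta(h)$ is always non-negative along $g_j$, and always at least $2M$ along $g_l$ for $l\ne j$. So all the required inequalities hold.
\end{proof}

Each constraint concerns a single word. The requirement of being a basis will relate different words, through the following observation.

\begin{lem}\label{lock}
Let $E$ be a free group, $F=E*\gp{\sigma_1}*\gp{\sigma_2}$, and $\sigma=\sigma_1\sigma_2$. Let $H$ be a subgroup of $E$, and $W_1,W_2\in E$. If $F$ is generated by $H$, $W_1\sigma_1$, $W_2\sigma_2$ and $\sigma E\sigma\m$, then $W_1$ and $W_2$ belong to $H$.
\end{lem}

\begin{proof}
Take the Schreier graph of $H$ in $E$, with base vertex $o=H$. For $j=1,2$, add an edge labelled $\sigma_j$ from $HW_j$ to $o$. If $W_1\notin H$, attach at $o$ a new path labelled $\sigma_1\sigma_2$. If $W_1\in H$ and $W_2\notin H$, attach at $o$ a new edge labelled $\sigma_2$. In both cases, attach a rose representing $E$ at the free end. The resulting graph immerses into the rose of $F$. All the given generators label closed paths at $o$, but $\sigma$ does not. So they do not generate $F$.
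\end{proof}

\subsection{Diophantine equations}

\begin{proof}[Proof of Theorem \ref{undec}]
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}, there is an integer polynomial $P(k,\cdot)$ which has an integer zero if and only if $k\in\calk$. We introduce unknowns for subexpressions, and three new unknowns for each product. The equation becomes a system in integer unknowns $z_1,\dots,z_d$, with $d$ a multiple of 3 independent of $k$, consisting of affine equations (depending on $k$) and of the equations
\[
z_{3i-2}\,z_{3i-1}=z_{3i}\qquad(1\le i\le d/3).
\]

Let $n=2d+6$. We rename the letters $t_1,\dots,t_n$ as
\[
\tau_1,\tau_2,\qquad \alpha_0,\dots,\alpha_d,\qquad \xi_0,\dots,\xi_d,\qquad \sigma_1,\sigma_2,
\]
and the unknown words $g_1,\dots,g_n$ as
\[
T_1,T_2,\qquad A_0,\dots,A_d,\qquad B_0,\dots,B_d,\qquad V_1,V_2.
\]
Let $E$ be generated by all letters other than $\sigma_1,\sigma_2$, and let $\sigma=\sigma_1\sigma_2$. We write $|g|_t$ for the exponent sum of a letter $t$ in $g$.

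We define two lists of equations on a word $g$. The list $\call_1$ consists of the equations $|g|_{\alpha_i}=1$ for $1\le i\le d$, and of the affine equations of the system with $z_i$ replaced by $|g|_{\xi_i}$. The list $\call_2$ consists of
\[
|g|_{\alpha_{3i-1}}=1,\qquad |g|_{\alpha_{3i}}=1,\qquad |g|_{\alpha_{3i-2}}=|g|_{\xi_{3i-1}},\qquad |g|_{\xi_{3i-2}}=|g|_{\xi_{3i}}\qquad(1\le i\le d/3).
\]
Each equation has the form $\varphi(g)=\theta$, where $\varphi$ is an integer combination of exponent sums of letters $\alpha_i,\xi_i$ with $i\ge1$. Let $M\ge1$ bound all coefficients and constant terms in absolute value. We impose:
\begin{enumerate}[(a)]
\item $g_0=1$, \ $T_j\in\gp{\tau_1,\tau_2}$, \ $A_i\in\gp{\tau_1,\tau_2,\alpha_i,\xi_i}$, and $|A_0|_{\alpha_0}\ge1$;
\item $B_i\in\sigma E\sigma\m$;
\item $V_j=W_j\sigma_j$, where $W_j\in E$ does not involve $\tau_j$ and $|W_j|_{\alpha_0}=0$;
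\item $\pm\varphi(V_j)+|V_j|_{\xi_0}+|V_j|_{\tau_j}\ge\pm\theta$, for both choices of the common sign and every equation $\varphi=\theta$ of $\call_j$.
\end{enumerate}
The terms involving $\xi_0$ and $\tau_j$ in (d) will vanish on $V_j$. They are there to make the hypothesis on prefixes in Lemma \ref{count} attainable.

All these conditions are conjunctions of constraints. This is clear for (a) and (d). For (b), require $1\ge|\cdot|_{\sigma_1}\ge|\cdot|_{\sigma_2}\ge0$ at all letters, $|\cdot|_{\sigma_2}\ge1$ at the letters of $E$, and $|B_i|_{\sigma_1}\le0$. The reduced words with these properties are exactly those of $\sigma E\sigma\m$. For (c), forbid $\sigma_{3-j}$ and $\tau_j$, and require $0\le|\cdot|_{\sigma_j}\le1$ at all letters, $|\cdot|_{\sigma_j}\le0$ at the letters of $E$, $|V_j|_{\sigma_j}\ge1$, and $\pm|V_j|_{\alpha_0}\ge0$.

Let $G$ be the group provided by Lemma \ref{count}. By Proposition \ref{red}, we must show that the system has a solution if and only if there is a compatible tuple $(1,g_1,\dots,g_n)$ with $g_1,\dots,g_n$ a basis.

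$\bullet$ Suppose that there is such a tuple. It satisfies (a)--(d). By Lemma \ref{lock}, $W_1$ and $W_2$ belong to $H=\gp{T_1,T_2,A_0,\dots,A_d}$. The only generator of $H$ which may involve $\alpha_i$ or $\xi_i$ is $A_i$. So, for $h\in H$, the vector $(|h|_{\alpha_i},|h|_{\xi_i})$ is a multiple of $(|A_i|_{\alpha_i},|A_i|_{\xi_i})$.

For $i=0$, conditions (a) and (c) give $|W_j|_{\xi_0}=0$. Then (d) says that $W_j$ satisfies the equations of $\call_j$. Let $z_i=|W_1|_{\xi_i}$ for $1\le i\le d$. These integers satisfy the affine equations. Since $|W_1|_{\alpha_i}=1$, we have $|h|_{\xi_i}=z_i|h|_{\alpha_i}$ for all $h\in H$. Applying this to $W_2$ and using $\call_2$, we get
\[
z_{3i}=|W_2|_{\xi_{3i}}=|W_2|_{\xi_{3i-2}}=z_{3i-2}|W_2|_{\alpha_{3i-2}}=z_{3i-2}|W_2|_{\xi_{3i-1}}=z_{3i-2}\,z_{3i-1}.
\]

$\bullet$ Conversely, let $z_1,\dots,z_d$ be a solution. Given a large integer $N$, let $U_0=\alpha_0\xi_0^N$ and $U_i=\alpha_i\xi_i^{z_i}$ for $i\ge1$. Define
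\[
T_j=\tau_j,\qquad A_i=\tau_1^N\tau_2^NU_i,\qquad B_i=\sigma\xi_i\sigma\m,\qquad V_j=W_j\sigma_j,
\]
where
\[
W_1=\tau_2^N\,U_0\,\Bigl(\prod_{i=1}^dU_i\Bigr)\,U_0\m,\qquad
W_2=\tau_1^N\,U_0\,\Bigl(\prod_{i=1}^{d/3}U_{3i-2}^{z_{3i-1}}U_{3i-1}U_{3i}\Bigr)\,U_0\m.
\]
The subgroup generated by these $n$ words contains in turn the $\tau_j$, the $U_i$, the $W_j$, the $\sigma_j$, the $\xi_i$ and the $\alpha_i$. So they form a basis. Conditions (a)--(d) hold by construction.

It remains to check that $\delta\ge-M$ on all prefixes. The homomorphisms used for (a)--(c) are at least $-1$ on all prefixes. Let $\delta=\pm\varphi+|\cdot|_{\xi_0}+|\cdot|_{\tau_j}$ come from an equation $\varphi=\theta$ of $\call_j$. The values of $\varphi$ on prefixes are bounded independently of $N$. The words $A_i$ and $V_{3-j}$ contain $\tau_j^N$ before any letter appearing in $\varphi$, so $\delta\ge0$ on their prefixes if $N$ is large. Along $V_j$, the factor $U_0$ similarly ensures $\delta\ge0$ until we reach $U_0\m$, where $\delta$ decreases to $\pm\theta\ge-M$. Each of the words $T_1,T_2,B_i$ contains a single letter of $E$, so $\delta\ge-M$ on their prefixes as well. By Lemma \ref{count}, the tuple is compatible.
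\end{proof}

\section{Computing the rank of balanced groups}\label{sdec}

In this section we prove:

\begin{thm}\label{dec}
Given $\Gamma$ with $G$ balanced, and an integer $r\ge1$, one can compute a number $B$ with the following property: if $G$ is generated by $r$ elements, then it is generated by $r$ words of length at most $B$. In particular, $\rk(G)$ is computable.
\end{thm}

The last assertion follows from the first, because one can test whether a finite set generates $G$ by \cite[Theorem 1.1]{KWM}. For free vertex groups that folding algorithm only manipulates Stallings graphs, so it is uniform in $\Gamma$.

We fix $\Gamma$ and $r$, and we assume that $G$ is generated by $r$ elements. A quantity is \emph{bounded} if it has an upper bound computable from $\Gamma$ and $r$. A homomorphism between groups with given generators is bounded if it sends generators to words of bounded length.

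\subsection{Folding with bounded edge groups}

Subdividing edges, we may assume that $\Gamma$ has no loop. For each vertex $v$, choose a finite set $R_v\subset G_v$ of cyclically reduced words with the following properties: none is a proper power, none is conjugate to another or to the inverse of another, and each $c_\varepsilon$ with $o(\varepsilon)=v$ is conjugate to a power of some $\rho_\varepsilon\in R_v$. Conjugating edge inclusions does not change $G$, so we may assume $c_\varepsilon=\rho_\varepsilon^{l_\varepsilon}$. Let $L$ be the maximal length of the words in the sets $R_v$.

The next lemma is the only place where we use that $G$ is balanced.

\begin{lem}
One can compute positive integers $\omega(\rho)$, for $\rho\in\bigsqcup_vR_v$, such that each $\omega(\rho)$ is divisible by $(12rL)!$, and the numbers $\omega_\varepsilon=\omega(\rho_\varepsilon)/|l_\varepsilon|$ are integers with $\omega_\varepsilon=\omega_{\bar\varepsilon}$.
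\end{lem}

\begin{proof}
Form a graph with vertex set $\bigsqcup R_v$, in which $\varepsilon$ joins $\rho_\varepsilon$ to $\rho_{\bar\varepsilon}$. A closed path at $\rho$ yields a relation $g\m\rho^pg=\rho^q$, where $|p/q|$ is the product of the ratios $|l_\varepsilon/l_{\bar\varepsilon}|$ along the path. This product is 1, so the equations $\omega_\varepsilon=\omega_{\bar\varepsilon}$ have a positive rational solution. Multiply it by a suitable integer.
\end{proof}

Let $\Omega$ be the largest $\omega(\rho)$. For an edge $e$ of a carrier we write $\rho_e,\omega_e$ for $\rho_{\pi(e)},\omega_{\pi(e)}$, and we let
\[
z_e=\hat c_e^{\,\omega_e}=\gamma_e\rho_e^{\pm\omega(\rho_e)}\gamma_e\m.
\]

We now equip carriers with \emph{weights}, that is, integers $k_e=k_{\bar e}\ge0$ such that $\hat c_e^{\,k_e}\in H_{o(e)}$. A weighted carrier defines a graph of groups $\calg$, with vertex groups $H_x$, in which the edge $e$ identifies $\hat c_e^{\,k_e}$ with $\hat c_{\bar e}^{\,k_e}$. An edge is \emph{active} if $k_e\ne0$.

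\begin{dfn}[good]
A weighted carrier is \emph{good} if it is full, $\pi$ is surjective, the groups $H_x$ are finitely generated, $\pi_1(\calg)$ has rank at most $r$, and $k_e$ divides $\omega_e$ for every active edge.
\end{dfn}

The rank of a group is at least the number of generators minus the number of relations in any finite presentation. For a good carrier, this gives
\begin{equation}\label{euler}
\sum_x\bigl(\rk(H_x)-1\bigr)+\#\{\text{inactive edges}\}\le r-1.
\end{equation}
If some $H_x$ is non-trivial, a maximal subtree rooted at $x$ shows that there are at least as many inactive edges as vertices with trivial group. So the sum of $\rk(H_x)-1$ over the non-trivial groups is at most $r-1$. In particular $\rk(H_x)\le r$ for all $x$.

Folding may create very high powers of the elements $\hat c_e$. The next lemma allows us to extract roots of these powers at no cost.

\begin{lem}\label{root}
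Let $e$ be an edge with origin $x$ in a good carrier, with $\kappa_e\ne0$ and $z_e\notin H_x$. Replacing $H_x$ by $H'_x=\gp{H_x,\gamma_e\rho_e\gamma_e\m}$ yields a good carrier.
\end{lem}

\begin{proof}
Let $\rho=\rho_e$, and let $k\ge1$ be minimal such that $\rho^k$ labels a closed path $P$ at the vertex $H_x\gamma_e$ of the Schreier graph. Since $k$ does not divide $\omega(\rho)$, we have $k>12rL$.

An oriented edge and a position in $\rho$ determine how $P$ continues. By minimality of $k$, the path $P$ crosses each edge at most $2|\rho|$ times, so it crosses more than $6rL$ different edges. The core of the Schreier graph is a union of at most $3r$ arcs whose interior vertices have valence 2 in the core and differ from $H_x\gamma_e$. So $P$ runs through such an arc $I$ of length greater than $2L$.

Suppose that a closed path $P'$, labelled by a power of some $\rho'\in R_{\pi(x)}$, also runs through $I$. The label of $I$ has periods $|\rho|$ and $|\rho'|$, and is longer than their sum. By the theorem of Fine and Wilf \cite{FW}, their gcd is also a period. As $\rho$ and $\rho'$ are not proper powers, $\rho'$ is a cyclic permutation of $\rho^{\pm1}$, so $\rho'=\rho$. Moreover $\rho$ is not conjugate to its inverse and differs from its non-trivial cyclic permutations. Hence the label of $I$ determines the direction in which $\rho$ is read and the position in $\rho$. Thus $P'$ is a multiple of $P$, up to the choice of starting point, and $P$ runs through $I$ only once.

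If $f$ is an active edge with origin $x$, the word $\rho_f^{\omega(\rho_f)}$ labels a closed path at $H_x\gamma_f$. It is not a multiple of $P$, since $k$ does not divide $\omega(\rho)$. So the closed paths representing edge groups of $\calg$ avoid the interior of $I$, whose complement is connected.

Now subdivide and relabel $I$ so that the label of $P$ becomes freely equal to $\rho$. This defines an epimorphism $H_x\to H'_x$ which sends each $\hat c_f^{\,k_f}$ to an $H'_x$-conjugate of itself. So the fundamental group of the new graph of groups is a quotient of $\pi_1(\calg)$. The other conditions for being good are clear.
\end{proof}

We use three moves on good carriers.
\begin{itemize}
\item A \emph{root move} is the operation of Lemma \ref{root}.
\item A \emph{push} applies to an edge $e$ from $x$ to $y$ with $z_e\in H_x$ and $k_e\ne\kappa_e$. It replaces $k_e$ by its divisor $\kappa_e$, and $H_y$ by $\gp{H_y,\hat c_{\bar e}^{\,\kappa_e}}$.
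\item A \emph{fold} of a foldable pair $e,e'$, as in Section \ref{prel}, is performed only when $k_f=\kappa_f$ for all oriented edges $f$. Then $k_e=k_{e'}$ by (\ref{fold}).
\end{itemize}
Pushes and folds induce epimorphisms on $\pi_1(\calg)$, so they also preserve goodness.

\begin{lem}\label{seq}
There is a finite sequence of good carriers, each obtained from the previous one by a move, such that the first graph of groups has trivial groups and Betti number $r$, and the last is isomorphic to $\Gamma$.
\end{lem}

\begin{proof}
Start with the rose associated to $r$ generators. It covers every non-separating edge of $\Gamma$, and we attach to it a copy of a maximal subtree of $\Gamma$, with trivial groups, to make $\pi$ surjective. All weights are 0.

If $k_e\ne\kappa_e$ for some $e$, then $\kappa_e\ne0$, and we perform a push, preceded by a root move if $z_e\notin H_{o(e)}$. Otherwise we perform a fold, if possible. Only finitely many pushes can occur between two folds, and folds decrease the number of edges, so the process stops. At that point Lemma \ref{folded} shows that $\pi$ is bijective, $H_x=G_x$, and $k_e=1$.
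\end{proof}

\subsection{Collapsing}

The graphs of groups in this sequence may be arbitrarily large. We now collapse them to bounded size. Let $\calg$ come from a good carrier.

\begin{dfn}[collapsible forest]
A \emph{collapsible forest} is a forest $\Phi$ containing all vertices of $\calg$, with a root in each component, such that the group of each edge of $\Phi$ equals the group of its endpoint further from the root.
\end{dfn}

Collapsing each component of $\Phi$ to its root gives a graph of groups $\calg/\Phi$ with the same fundamental group. Its vertex groups are the groups $H_x$ of the roots.

\begin{lem}\label{coll}
\begin{enumerate}
\item In $\calg/\Phi$, every edge group at $x$ is represented by a closed path of length at most $L\Omega$ in the Schreier graph of $H_x$.
\item Given a set $Z$ of at most three vertices, there is a collapsible forest $\Phi$, having the vertices of $Z$ among its roots, such that the number of edges of $\calg/\Phi$ is bounded.
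\end{enumerate}
\end{lem}

\begin{proof}
Let $f,f'$ be active edges with origin $y$, where $H_y$ is cyclic. The elements $\gamma_f\rho_f\gamma_f\m$ and $\gamma_{f'}\rho_{f'}\gamma_{f'}\m$ generate the same maximal cyclic subgroup of $G_y$, so $\rho_f=\rho_{f'}$ and $z_f=z_{f'}^{\pm1}$. Also, the edge $f$ identifies $z_f$ with $z_{\bar f}$. Thus, along a chain of active edges and cyclic vertex groups, all the groups $\gp{z_f}$ are identified with a single group $\gp z$. It has index at most $\Omega$ in each group of the chain.

In particular, a non-trivial edge group of $\calg/\Phi$ at $x$ lies between $\gp{z_f}$ and $\gp{\hat c_f}$ for some edge $f$ of $\calg$ with origin $x$. This proves 1.

For 2, choose $\Phi$ maximal. Let $x\notin Z$ be a vertex of $\calg/\Phi$. No edge at $x$ other than a loop has group equal to $H_x$. Indeed, we could otherwise move the root of the component of $x$ to the origin of that edge, and add the edge to $\Phi$.

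We may assume that $\calg/\Phi$ has more than one vertex, since $\beta\le r$. Then only vertices of $Z$ may carry the trivial group. Inequality (\ref{euler}), which also holds for $\calg/\Phi$, bounds the number of inactive edges and the number of non-cyclic vertex groups. The group of a vertex of valence one outside $Z$ is not normally generated by its edge group. Killing all edge groups and applying Grushko's theorem, we see that there are at most $r$ such vertices. As $\beta\le r$, the number of vertices of valence at least 3 is bounded too.

It remains to bound the length of a string $x_1,x_2,\dots$ of consecutive vertices outside $Z$, all of valence 2, with all vertex and edge groups infinite cyclic. Each $x_i$ has a left label and a right label, namely the indices in $H_{x_i}$ of the two edge groups. Both are at least 2. As in \cite{Le}, a substring $x_i,\dots,x_j$ is a \emph{$p$-plateau} if the prime $p$ divides the left label of $x_i$ and the right label of $x_j$, but no other label of the substring.

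Consider a string containing no plateau. No prime divides both the left label of some $x_i$ and the right label of some $x_j$ with $j\ge i$, since a closest such pair would bound a plateau. Now the index of $\gp z$ is multiplied by the left label when we enter a vertex, and divided by the right label when we leave it. So the product of all right labels divides the initial index, which is at most $\Omega$. The string therefore has at most $\log_2\Omega$ vertices.

Given disjoint plateaux, kill all stable letters, all vertex groups outside the plateaux, and the $p$-th powers in the vertex groups of each $p$-plateau. The quotient is a free product with one factor $\Z/p\Z$ for each plateau. So there are at most $r$ disjoint plateaux, and strings have bounded length.
\end{proof}

\subsection{Shortening the sequence}

Let $D$ bound the number of edges in the second assertion of Lemma \ref{coll}, as well as the number of edges of $\Gamma$.

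To write a presentation for the fundamental group of a graph of free groups with cyclic edge groups, we choose a maximal subtree, a basis of each vertex group, and at each end of each edge a word representing the conjugacy class of the generator of the edge group. We call the presentation \emph{short} if there are at most $2D$ edges, the bases have at most $r$ elements, and the edge words have length at most $L\Omega$. Up to renaming generators, the number of short presentations is bounded. By Lemma \ref{coll}, if $\calg/\Phi$ has at most $2D$ edges, it has a short presentation, with bases given by maximal subtrees of Stallings graphs.

Changing the maximal subtree, or replacing an edge word by a conjugate word of bounded length, changes a presentation of bounded size by a bounded isomorphism. Consequently, a bounded epimorphism of vertex groups which respects the conjugacy classes of the edge words extends to a bounded epimorphism of fundamental groups.

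\begin{lem}\label{free}
\begin{enumerate}
\item In a free group of bounded rank, let $(p_i)$ and $(p'_i)$ be bounded families of words of bounded length. If some automorphism sends each $p_i$ to a conjugate of $p'_i$, then some bounded automorphism does.
\item Let $f:\Sigma\to\Sigma'$ be a composition of Stallings folds between finite connected graphs, with $\beta(\Sigma)$ bounded. Let $(p_i)$ be a bounded family of closed paths of bounded length in $\Sigma$. With respect to bases given by maximal subtrees, there is a bounded epimorphism $\pi_1(\Sigma)\to\pi_1(\Sigma')$ sending the conjugacy class of each $p_i$ to that of $f(p_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
In 1 there are finitely many instances. For each of them, Whitehead's algorithm for tuples of cyclic words \cite[Section I.4]{LS} decides whether an automorphism exists, and finds one if so.

For 2, note that in every intermediate graph, and for every maximal subtree, the images of the $p_i$ are represented by words of bounded length. At most $\beta(\Sigma)$ of the folds fail to be homotopy equivalences. Such a fold identifies two edges with the same endpoints. If we choose a maximal subtree avoiding one of them, it sends each basis element to a basis element or to 1. The isomorphisms induced before, between and after these folds may be replaced by bounded ones, by the first assertion.
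\end{proof}

\begin{lem}\label{same}
Let $\calg$ come from a good carrier, and let $\Phi,\Phi'$ be collapsible forests, each omitting at most $D$ edges. There is a bounded isomorphism from any short presentation of $\calg/\Phi$ to any short presentation of $\calg/\Phi'$.
\end{lem}

\begin{proof}
Two short presentations of the same graph of groups are related by a bounded isomorphism: apply the first assertion of Lemma \ref{free} at each vertex. In general, $\Phi\cap\Phi'$ is a collapsible forest omitting at most $2D$ edges. Both $\calg/\Phi$ and $\calg/\Phi'$ are obtained from $\calg/(\Phi\cap\Phi')$ by a bounded number of collapses. Each collapse removes a trivial vertex group, or eliminates the generator of a cyclic vertex group by setting it equal to an edge word. This is an isomorphism which is bounded in both directions.
\end{proof}

\begin{lem}\label{step}
Let $\calg'$ be obtained from $\calg$ by a move. There are collapsible forests $\Phi,\Phi'$ in $\calg,\calg'$, each omitting at most $D$ edges, and a bounded epimorphism from a short presentation of $\calg/\Phi$ to a short presentation of $\calg'/\Phi'$.
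\end{lem}

The epimorphism is not required to commute with the maps to $G$.

\begin{proof}
Let $Z$ consist of the vertices involved in the move: $x$ for a root move, $x,y$ for a push, and $x,y,y'$ for a fold. Let $\Phi$ be given by Lemma \ref{coll}. The move only affects roots and edges joining roots, so the image $\Phi'$ of $\Phi$ is collapsible in $\calg'$. We use short presentations coming from sufficiently large Stallings graphs $\Sigma_x$ of the groups $H_x$. Exactly one vertex group of $\calg'/\Phi'$ is new. In each case we describe a labelled graph $\Sigma$ which folds onto a Stallings graph of that group.

$\bullet$ For a root move, $\Sigma$ is $\Sigma_x$ with the arc $I$ relabelled, as in the proof of Lemma \ref{root}. The paths representing edge groups avoid $I$, so using $\Sigma$ in place of $\Sigma_x$ does not change the presentation. Let $p$ be the trivial path.

$\bullet$ For a push, $\Sigma$ is $\Sigma_y$ with a circle labelled $c_{\bar e}^{\kappa_e}$ attached at $H_y\gamma_{\bar e}$. Let $p$ be the closed path which reads $c_{\bar e}^{k_e}$ in $\Sigma_y$ from this vertex, then goes $k_e/\kappa_e$ times backwards around the circle. We add a generator for the circle and set it equal to $\hat c_e^{\,\kappa_e}\in H_x$ across the edge $e$. The old relation of $e$ becomes $p=1$.

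$\bullet$ For a fold, write $\gamma_{e'}=h\gamma_ec_e^k$ as in Section \ref{prel}. We obtain $\Sigma$ by joining the vertex $H_y\gamma_{\bar e}c_{\bar e}^k$ of $\Sigma_y$ to the vertex $H_{y'}\gamma_{\bar e'}$ of $\Sigma_{y'}$ by a path $J$ of length 2 with freely trivial label. Thus $\pi_1(\Sigma)$ is $H_y*H_{y'}$ if $y\ne y'$, and $H_y*\Z$ if $y=y'$. There is a closed path labelled $c_{\bar e}^{k_e}$ at each end of $J$. Let $p$ follow the first one, then $J$, then the second one backwards, then $J$ backwards. By (\ref{fold}), we may use the same edge word in $H_x$ for $e$ and $e'$. The relations of $e$ and $e'$ are then equivalent to the relation of $e$ together with $p=1$, where the stable letter of $e'$ becomes the extra generator of $\pi_1(\Sigma)$ if $y=y'$.

In all cases, a bounded isomorphism has turned the presentation of $\calg/\Phi$ into one based on the graph underlying $\calg'/\Phi'$, with $\pi_1(\Sigma)/\langle\!\langle p\rangle\!\rangle$ in place of the new vertex group. The path $p$ and the paths representing edge groups in $\Sigma$ have bounded length, and $\beta(\Sigma)\le2r$. Folding $\Sigma$ makes $p$ null-homotopic, and sends the other paths to paths representing the edge groups of $\calg'/\Phi'$. The second assertion of Lemma \ref{free} provides a bounded epimorphism of vertex groups with the same effect on conjugacy classes. It extends to the required epimorphism.
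\end{proof}

\begin{proof}[Proof of Theorem \ref{dec}]
Apply Lemmas \ref{step} and \ref{same} alternately along the sequence of Lemma \ref{seq}, using the forest with no edges for the last term. We get a sequence of short presentations, starting with a free group of rank $r$ and ending with the presentation of $G$ given by $\Gamma$. Each maps onto the next by an epimorphism, and these epimorphisms are uniformly bounded.

If a presentation occurs twice, we delete the part of the sequence between the two occurrences. Since the number of short presentations is bounded, we end up with a sequence of bounded length. The composition is a bounded epimorphism from $F_r$ onto $G$.
\end{proof}

\begin{thebibliography}{KWM}

\bibitem[An]{An} M.~Anshel, \emph{Decision problems for HNN groups and vector addition systems}, Math. Comp. 30 (1976), 154--156.

\bibitem[ACK]{ACK} D.~Ascari, M.~Casals-Ruiz, I.~Kazachkov, \emph{On the isomorphism problem for cyclic JSJ decompositions: vertex elimination}, arXiv:2507.16482.

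\bibitem[BMS]{BMS} G.~Baumslag, C.~F.~Miller III, H.~Short, \emph{Unsolvable problems about small cancellation and word hyperbolic groups}, Bull. London Math. Soc. 26 (1994), 97--101.

\bibitem[Be]{Be} B.~Beeker, \emph{Multiple conjugacy problem in graphs of free abelian groups}, arXiv:1106.3978.

\bibitem[BW]{BW} H.~Bigdely, D.~T.~Wise, \emph{Quasiconvexity and relatively hyperbolic groups that split}, Michigan Math. J. 62 (2013), 387--406.

\bibitem[BS]{BS} J.~R.~B\"uchi, S.~Senger, \emph{Definability in the existential theory of concatenation and undecidable extensions of this theory}, Z. Math. Logik Grundlag. Math. 34 (1988), 337--342.

\bibitem[CG]{CG} L.~Ciobanu, A.~Garreta, \emph{Group equations with abelian predicates}, arXiv:2204.13946.

\bibitem[Du]{Du} M.~J.~Dunwoody, \emph{Folding sequences}, Geom. Topol. Monogr. 1 (1998), 139--158.

\bibitem[FW]{FW} N.~J.~Fine, H.~S.~Wilf, \emph{Uniqueness theorems for periodic functions}, Proc. Amer. Math. Soc. 16 (1965), 109--114.

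\bibitem[HW]{HW} T.~Hsu, D.~T.~Wise, \emph{Cubulating graphs of free groups with cyclic edge groups}, Amer. J. Math. 132 (2010), 1153--1188.

\bibitem[KW1]{KW1} I.~Kapovich, R.~Weidmann, \emph{Freely indecomposable groups acting on hyperbolic spaces}, Internat. J. Algebra Comput. 14 (2004), 115--171.

\bibitem[KW2]{KW2} I.~Kapovich, R.~Weidmann, \emph{Kleinian groups and the rank problem}, Geom. Topol. 9 (2005), 375--402.

\bibitem[KWM]{KWM} I.~Kapovich, R.~Weidmann, A.~Myasnikov, \emph{Foldings, graphs of groups and the membership problem}, Internat. J. Algebra Comput. 15 (2005), 95--128.

\bibitem[Le]{Le} G.~Levitt, \emph{Generalized Baumslag--Solitar groups: rank and finite index subgroups}, Ann. Inst. Fourier 65 (2015), 725--762.

\bibitem[LS]{LS} R.~C.~Lyndon, P.~E.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[Ma]{Ma} Yu.~Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

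\bibitem[SW]{SW} S.~Shepherd, D.~J.~Woodhouse, \emph{Quasi-isometric rigidity for graphs of virtually free groups with two-ended edge groups}, arXiv:2007.10034.

\bibitem[St]{St} J.~R.~Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983), 551--565.

\bibitem[WW]{WW} R.~Weidmann, T.~Weller, \emph{Foldings in relatively hyperbolic groups}, arXiv:2403.17686.

\bibitem[Wil]{Wil} H.~Wilton, \emph{One-ended subgroups of graphs of free groups with cyclic edge groups}, arXiv:1102.2866.

\bibitem[Wi]{Wi} D.~T.~Wise, \emph{Subgroup separability of graphs of free groups with cyclic edge groups}, Q. J. Math. 51 (2000), 107--129.

\end{thebibliography}

\end{document}
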